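\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\M{\mathcal M}
\def\A{\mathcal A}
\def\I{\mathcal I}
\def\Sp{\mathbf S}
\def\one{\mathbf 1}
\def\E{\mathsf E}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\ba{\mathbf a}
\def\bb{\mathbf b}
\def\bc{\mathbf c}
\def\lc{\lesssim}
\def\gc{\gtrsim}
\def\Om{\Omega}
\def\om{\omega}
\def\vphi{\varphi}
\def\eps{\varepsilon}
\def\ga{\gamma}
\def\inn#1#2{\langle#1,#2\rangle}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Rough maximal operators below $L\log L$]{Noncommutative maximal operators with rough kernels below $L\log L$}
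\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in the plane the noncommutative maximal operator with a rough kernel $\Om$ is of weak type $(1,1)$ whenever $\Om\in L(\log^+L)^\alpha(\Sp^1)$ with $\alpha>1/2$. This is new even for scalar functions. We also show that in every dimension $d\ge4$ the weak type $(1,1)$ bound fails for some $\Om\in L_1(\Sp^{d-1})$, already for scalar functions. This answers a question of Stein in these dimensions. For $d\ge6$ a positive power of the logarithm is necessary.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Let $d\ge2$, and let $\Om$ be homogeneous of degree zero on $\R^d\setminus\{0\}$ and integrable on $\Sp^{d-1}$. The associated rough maximal operator is
\[
M_\Om f(x)=\sup_{r>0}|M_rf(x)|,\qquad M_rf(x)=\frac1{|B(x,r)|}\int_{B(x,r)}\Om(x-y)f(y)\,dy .
\]
The method of rotations bounds it on $L_p$ for $p>1$, but gives nothing at $p=1$. The weak type $(1,1)$ bound was obtained by R.~Fefferman \cite{Fef78} under an entropy condition, by S.~Hudson \cite{Hud87} for certain monotone kernels in the plane, and by M.~Christ \cite{Chr88} for $\Om\in L_q(\Sp^1)$, $q>1$. M.~Christ and J.~L.~Rubio de Francia \cite{CR88} reached $\Om\in L\log^+L(\Sp^{d-1})$ in all dimensions. E.~M.~Stein asked whether $\Om\in L_1(\Sp^{d-1})$ is enough (see \cite{Ste93}, \cite{Ste98} and \cite[Question 8]{GS99}). Recently Y.~Chen and Z.~Ji \cite{CJ26} enlarged $L\log^+L$ by adding a space defined through the Hausdorff content of the level sets of $\Om$. As far as we know, no condition on size alone weaker than $L\log^+L$ was known to suffice in any dimension, and no counterexample was known.

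For operator-valued functions, the case $\Om=1$ is due to T.~Mei \cite{Mei07}. Using the Calder\'on--Zygmund decomposition of J.~Parcet \cite{Par09} and the microlocal method of A.~Seeger \cite{See96}, X.~Lai \cite{Lai24} proved the weak type $(1,1)$ bound for $\Om\in L(\log^+L)^2(\Sp^{d-1})$. Noncommutative rough singular integrals with $L\log^+L$ kernels have since been treated in \cite{CLW26} and \cite{HWWX26}, and their maximal truncations by J.~Cao and W.~Li \cite{CL26}. Subtracting two truncations and using Mei's theorem, one deduces from \cite{CL26} that the exponent $2$ in Lai's theorem can be replaced by $1$. So the classical and the noncommutative theories both stand at $L\log^+L$.

Let us fix the setting. Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. Put $\A=L_\infty(\R^d)\overline\otimes\M$, with the trace $\vphi(f)=\int\tau(f(x))\,dx$, and write $\|\cdot\|_p$ for the norm of $L_p(\A)$.

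\begin{definition}
A family of linear maps $\{T_i\}$ is of \emph{maximal weak type $(1,1)$ with constant $C$} if for all $f\in L_1(\A)$ and $\lambda>0$ there is a projection $e\in\A$ with
\[
\sup_i\|e(T_if)e\|_\infty\le\lambda\qquad\text{and}\qquad\lambda\vphi(1-e)\le C\|f\|_1 .
\]
\end{definition}

For $\M=\mathbb C$ this is the usual weak type bound for $\sup_i|T_if|$. Our first result goes below $L\log^+L$ in the plane.

\begin{theorem}\label{t:plane}
Let $d=2$ and $\Om\in L(\log^+L)^\alpha(\Sp^1)$ for some $\alpha>1/2$. Then $\{M_r\}_{r>0}$ is of maximal weak type $(1,1)$, with a constant depending only on $\Om$.
\end{theorem}

Our second result shows that in higher dimensions the logarithm cannot be removed, even for $\M=\mathbb C$. The choice $\psi=1$ gives a negative answer to Stein's question for all $d\ge4$.

\begin{theorem}\label{t:counter}
Let $\psi:[0,\infty)\to[1,\infty)$ be nondecreasing. Assume that, as $t\to\infty$, either
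\begin{enumerate}
\item[(i)] $d\ge4$ and $\psi(t)=o(\log\log t)$, or
\item[(ii)] $d\ge6$ and $\psi(t)=O((\log t)^\alpha)$ for some $\alpha<\frac12-\frac2{d-1}$.
\end{enumerate}
Then there is $\Om\ge0$ with $\int_{\Sp^{d-1}}\Om\,\psi(\Om)\,d\sigma<\infty$ such that $M_\Om$ does not map $L_1(\R^d)$ to $L_{1,\infty}(\R^d)$.
\end{theorem}

The strategy for Theorem \ref{t:plane} is as follows. For a kernel of integral $1$ and height $2^n$ we prove the bound $\sqrt n\log n$, where the earlier methods give $n$. The Calder\'on--Zygmund decomposition, in the form of \cite{CCP22}, serves only to reduce matters to $n$ consecutive scales. We then regard $f^{1/2}$ as a function of position and direction, and remove its mass from heavy tubes. At angles larger than $2^{-6n}$ we use a greedy choice of projections, an $L_2$ estimate of the kind introduced by A.~C\'ordoba \cite{Cor77}, and the Rademacher--Menshov argument. At smaller angles we use resolvents in place of projections, and pay an $L_1$ estimate on about $\log n$ scales. The idea of a short $L_1$ range between an exceptional set and an $L_2$ range comes from Seeger, Tao and Wright \cite{STW04}.

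For Theorem \ref{t:counter} we take $f$ and $\Om$ on Cantor sets built from lattices, with random choices in $f$. The number of lines through a point then behaves like a critical branching process. Random Cantor sets were used in a related way in \cite{PS02} and \cite{BK08}. The point here is that in high dimensions the rare resonances between two lattices dominate the variance of the process.

In Section \ref{s:red} we reduce Theorem \ref{t:plane} to a trace estimate. Section \ref{s:main} derives that estimate from three lemmas, which are proved in Sections \ref{s:coarse} and \ref{s:fine}. Section \ref{s:counter} proves Theorem \ref{t:counter} and can be read on its own.

\subsection*{Further remark} The two theorems do not determine the best exponent in any dimension. We do not improve the sufficient condition $L\log^+L$ for $d\ge3$, and Stein's question remains open for $d=2$ and $d=3$.

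\subsection*{Notation} The constants $c$, $C$ and those implicit in $\lc$ depend at most on $d$. We write $\avg_E$ for the mean over $E$, and $CE$ for the concentric dilate of an interval or a parallelogram $E$. For an operator $x$ we put $|x|^2=x^*x$. We often use the inequality $|\int x\,d\mu|^2\le\|\mu\|\int|x|^2d|\mu|$ for scalar measures $\mu$. Like the Sobolev and Poincar\'e inequalities for $|x|^2$ used below, it follows from its Hilbert space version by applying $x$ to a vector.

\section{Reduction to a trace estimate}\label{s:red}

In Sections \ref{s:red}--\ref{s:fine} we have $d=2$.

\emph{Step 1}. Split $f$ and $\Om$ into four positive parts, cut $\Sp^1$ into eight arcs, and use the symmetries of the square. We may then assume that $f\ge0$ and $\Om(y)=\om(y_1/y_2)\one_{\{y_2>0\}}$, where $\om\ge0$ vanishes outside $[0,1)$. Put $\ga_\theta=(\theta,1)$ and $d\nu=\om\,d\theta$. Fix $\chi\in C_c^\infty((1/2,4))$, nonnegative, positive on $[1,2]$, and of integral $1$. Define
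\begin{align*}
A_jf(x)&=\iint f(x-2^jr\ga_\theta)\chi(r)\,dr\,d\nu(\theta),\\
X_jh(y,\theta)&=\int h(y+2^jr\ga_\theta)\chi(r)\,dr .
\end{align*}
Since $M_rf\lc\sum_{2^j\le r}(2^j/r)^2A_jf$, it is enough to treat $\{A_j\}_{j\in\Z}$.

\emph{Step 2}. We reduce to the following quantitative statement.

\begin{theorem}\label{t:quant}
Let $n\ge100$ be an integer, $0\le\om\le2^n$ and $\int\om\le1$. Then $\{A_j\}_{j\in\Z}$ is of maximal weak type $(1,1)$ with constant $CW$, where $W=\sqrt n\log n$.
\end{theorem}

For general $\om$, let $\om_0$ be its restriction to $\{\om\le2\}$, and let $\om_k$, $k\ge1$, be its restriction to $\{2^{2^{k-1}}<\om\le2^{2^k}\}$. Put $c_k=2^{-k}+\int\om_k$. Theorem \ref{t:quant} applies to $\om_k/c_k$ with $n=100\cdot2^k$. We use it for $\om_k$ at the height $\lambda/(2(k+1)^2)$ and take the infimum of the resulting projections. This gives the constant $C\sum_k(k+1)^32^{k/2}c_k$, which is finite under the assumption of Theorem \ref{t:plane}.

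\emph{Step 3}. Call $f$ \emph{elementary} if it is a positive step function on finitely many dyadic squares, with values in $p\M p$ for a projection $p$ of finite trace. Every $0\le f\in L_1(\A)$ satisfies $f\le\sum_{k\ge1}f^{(k)}$ with $f^{(k)}$ elementary and $\|f^{(k)}\|_1\lc4^{-k}\|f\|_1$. Using the heights $2^{-k}\lambda$, we may assume that $f$ is elementary. Replacing $\M$ by $p\M p$, we may assume that $\tau$ is finite.

It also suffices to treat finite sets of $j$, with uniform constants. Indeed, if $x$ is a weak-$*$ cluster point of the corresponding projections, then $\|(A_jf)^{1/2}x\|_\infty^2\le\lambda$ for all $j$. The projection $e=\one_{[1/2,1]}(x)$ then works at the height $4\lambda$, and $1-e\le2(1-x)$.

\emph{Step 4}. From now on $\om$, $n$, $W$ are as in Theorem \ref{t:quant}, and $h$, $h_j$ denote projections in $\A$ of finite trace.

\begin{proposition}\label{p:trace}
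For elementary $f$ there is a projection $e$ with $\vphi(1-e)\lc W\|f\|_1$ such that every finite family of projections $h_j\le e$ satisfies
\begin{equation}\label{e:trace}
\sum_j\vphi(h_jA_jf)\lc\sum_j\vphi(h_j)+W\|f\|_1 .
\end{equation}
\end{proposition}

Let $C_1$ be the constant in \eqref{e:trace}. Given a finite set of $j$, define successively $h_j=\one_{(2C_1,\infty)}(e_j(A_jf)e_j)$, where $e_j=e-\sum_{i<j}h_i$. Then $2C_1\vphi(h_j)\le\vphi(h_jA_jf)$, so \eqref{e:trace} gives $\sum\vphi(h_j)\le W\|f\|_1$. The projection $e-\sum h_j$ works at the height $2C_1$. By homogeneity, Theorem \ref{t:quant} follows.

\section{Proof of Proposition \ref{p:trace}}\label{s:main}

\subsection{Three lemmas}
For an interval $I\subset[0,1)$ with center $\theta_I$, put
\[
T_{j,I}=\{y:\ |y_2|\le2^j,\ |y_1-\theta_Iy_2|\le2^j|I|\}.
\]
Let $\delta=2^{-6n}$, and define
\[
B_jf(x)=\sum_{|I|=\delta}\nu(I)\avg_{x+T_{j,I}}f ,
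\]
where the sum runs over the dyadic intervals of length $\delta$ in $[0,1)$. Let $\E_k$ be the conditional expectation for the dyadic squares of side $2^k$. The first lemma removes the angular scales finer than $\delta$, and the second deals with the remaining ones.

\begin{lemma}\label{l:fine}
Let $f$ be elementary with $\E_{2n-1}f\le4$. There is a projection $e$ with $\vphi(1-e)\lc\|f\|_1$ such that, for all $h_j\le e$,
\[
\sum_{n\le j<2n}\vphi(h_jA_jf)\lc\sum_{n\le j<2n}\big(\vphi(h_jB_{j+7}f)+\vphi(h_j)\big)+\log n\,\|f\|_1 .
\]
\end{lemma}

\begin{lemma}\label{l:coarse}
Let $f$ be elementary and let $J$ consist of $n$ consecutive integers. There is a projection $e$ with $\vphi(1-e)\lc W\|f\|_1$ such that, for all $h_j\le e$,
\[
\sum_{j\in J}\vphi(h_jB_jf)\lc\sum_{j\in J}\vphi(h_j)+W\|f\|_1 .
\]
\end{lemma}

The third lemma separates distant scales.

\begin{lemma}\label{l:osc}
Let $U=\int X_jh(\cdot,\theta)\,d\nu(\theta)$ and $k<j$. There is $V=\E_kV$ such that $(U-\E_kU)^2\le V$ and $\|V\|_1\lc2^{n-(j-k)/2}\vphi(h)$.
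\end{lemma}

\subsection{Localization to $n$ scales}
Put $f_k=\E_kf$. We use Cuculescu's projections \cite{Cuc71}, defined by $q_k=1$ for large $k$ and
\[
q_k=q_{k+1}\one_{[0,1]}(q_{k+1}f_kq_{k+1}),\qquad p_k=q_{k+1}-q_k .
\]
They satisfy $q_kf_kq_k\le1$, $q_{k+1}f_kq_{k+1}\le4$, $p_kf_kq_k=0$ and $\vphi(p_k)\le\vphi(p_kf)$. Since $f$ is elementary, $q_k$ equals a fixed projection $q$ for all sufficiently negative $k$, and $qfq\le1$.

Let $1-\zeta(x)$ be the supremum of the values of $p_k$ on the dyadic squares $Q$ of side $2^k$ with $x\in9Q$, over all $k$. Then $\vphi(1-\zeta)\lc\|f\|_1$.

Split $\Z$ into the blocks $J=[in,(i+1)n)$, $i\in\Z$. For each block put
\[
k_1=\min J-2n,\qquad k_2=\max J,\qquad f_J=(q_{k_2}-q_{k_1})f(q_{k_2}-q_{k_1}).
\]
Then $\sum_J\|f_J\|_1\le3\|f\|_1$. Also $f_J\le2q_{k_2}fq_{k_2}+2q_{k_1}fq_{k_1}$, so $\E_{k_2}f_J\le4$. After a dyadic dilation, Lemmas \ref{l:fine} and \ref{l:coarse} give a projection $e_J$ with $\vphi(1-e_J)\lc W\|f_J\|_1$ such that
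\begin{equation}\label{e:block}
\sum_{j\in J}\vphi(h_jA_jf_J)\lc\sum_{j\in J}\vphi(h_j)+W\|f_J\|_1\qquad(h_j\le e_J).
\end{equation}

Take $e=\zeta\wedge\bigwedge_Je_J$, let $h_j\le e$, and put $U_j=\int X_jh_j\,d\nu$. By the choice of $\zeta$ we have $U_jp_k=0$ for $k\ge j$. Hence, for $j\in J$,
\[
\vphi(h_jA_jf)=\vphi(U_jq_{k_2}fq_{k_2})\le2\vphi(h_jA_jf_J)+2\vphi(U_jq_{k_1}fq_{k_1}).
\]
The first term is covered by \eqref{e:block}. For the second, write
\[
q_{k_1}fq_{k_1}=qfq+\sum_{k<k_1}d_k,\qquad d_k=p_kfq_{k+1}+q_kfp_k .
\]
We have $\E_kd_k=p_kf_kp_k$ and $qfq+\sum_kp_kf_kp_k\le4$. Therefore
\[
\vphi(U_jq_{k_1}fq_{k_1})\le4\vphi(h_j)+\sum_{k<j-2n}|\vphi((U_j-\E_kU_j)d_k)| .
\]
For $q'=q_k$ or $q'=q_{k+1}$, Lemma \ref{l:osc} gives
\[
\|(U_j-\E_kU_j)q'f^{1/2}\|_2^2\le\vphi(Vq'f_kq')\le4\|V\|_1 .
\]
By the Cauchy--Schwarz inequality,
\[
|\vphi((U_j-\E_kU_j)d_k)|\lc2^{-(j-k-2n)/4}\vphi(h_j)^{1/2}\vphi(p_kf)^{1/2}.
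\]
The sum over all $j$ and $k<j-2n$ is $\lc\sum\vphi(h_j)+\|f\|_1$. This proves \eqref{e:trace}. \qed

\section{Proofs of lemmas related to the coarse angular scales}\label{s:coarse}

\subsection{A microlocal estimate}
Fix a smooth $\phi\ge0$ of integral $1$, supported in $[-1,1]$. Let $S_w$ be convolution with $w^{-1}\phi(\cdot/w)$ in the variable $y_1$, and let $S_0$ be the identity. For an interval $I$ put
\[
\Sigma_j(I)=\{s\ga_\theta:\ \theta\in I,\ 2^{j-2}\le s\le2^{j+3}\}.
\]

\begin{lemma}\label{l:micro}
Let $\I$ be a family of disjoint intervals in $[0,1)$ whose triples have bounded overlap. Given $j$ and $h$, there are $G_I\ge0$, $I\in\I$, with $\sum_I\|G_I\|_1\lc\vphi(h)$ such that, for $\theta\in I$ and $0\le w'\le w=2^j|I|$,
\begin{equation}\label{e:micro}
|X_j(S_{w'}-S_w)h(y,\theta)|^2\lc\int_{1/2}^4\int_{-1}^1G_I\big(y+2^jr\ga_\theta+(w'z,0)\big)\,dz\,dr .
\end{equation}
\end{lemma}

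\begin{proof}
We may take $j=0$. We have $1-S_{w'}=w'\partial_1\tilde S_{w'}$, where $\tilde S$ is defined like $S$ from the bounded function $\one_{[0,\infty)}-\int_{-\infty}^{\,\cdot}\phi$, which is supported in $[-1,1]$. Thus
\[
(S_{w'}-S_w)h=S_{w'}(1-S_w)h-\frac{w'}w\tilde S_{w'}(w\partial_1S_wh).
\]
Let $H$ be either $(1-S_w)h$ or $w\partial_1S_wh$. By convexity it suffices to show that $|X_0H(y,\theta)|^2\lc\int_{1/2}^4G_I(y+r\ga_\theta)\,dr$ for suitable $G_I$. Note that $\hat H$ is $\hat h$ times a function of size $O(\min(1,|I||\xi_1|))$.

Put $\ell=\xi\cdot\ga_{\theta_I}$ and $\Xi=\{\xi:|\ell|\le\max(1,\frac32|I||\xi_1|)\}$. Define $H_*$ and $H_k$, $k\ge0$, by
\[
\hat H_*=\one_\Xi\hat H,\qquad\hat H_k=(|I|\xi_1)^k\ell^{-k-1}\one_{\Xi^c}\hat H .
\]
On $\Xi^c$, integrate by parts in $r$ and expand $(\xi\cdot\ga_\theta)^{-1}=(\ell-(\theta_I-\theta)\xi_1)^{-1}$ in a geometric series. This gives
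\[
X_0H(y,\theta)=X_0H_*(y,\theta)+i\sum_{k\ge0}\Big(\frac{\theta_I-\theta}{|I|}\Big)^k\int H_k(y+r\ga_\theta)\chi'(r)\,dr .
\]
Since $|\theta_I-\theta|\le|I|/2$, we can take $G_I=|H_*|^2+\sum_k|H_k|^2$. By Plancherel's theorem it remains to check that $\sum_Im_I\lc1$, where
\[
m_I(\xi)=\min(1,|I||\xi_1|)^2\big(\one_\Xi+\ell^{-2}\one_{\Xi^c}\big)\le1 .
\]
Put $\theta_0=-\xi_2/\xi_1$. Only boundedly many $I$ have $\theta_0\in3I$. For the others,
\[
m_I(\xi)\lc\int_I|\xi_1|\min\big(1,|\xi_1|^{-2}|\theta-\theta_0|^{-2}\big)\,d\theta,
\]
and the sum of these integrals is bounded.
\end{proof}

\subsection{Proof of Lemma \ref{l:osc}}
Let $\varrho=2^{-\lfloor(j-k)/2\rfloor}$ and $w=2^j\varrho$. Write $U=U'+U''$ with $U'=\int X_jS_wh\,d\nu$. The Fourier multiplier taking $h$ to $U'$ is $O((1+w|\xi|)^{-2})$. By the Sobolev and Poincar\'e inequalities on each square,
\[
(U'-\E_kU')^2\lc\E_k\big(|2^k\partial_1U'|^2+|2^k\partial_2U'|^2+|4^k\partial_1\partial_2U'|^2\big).
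\]
The right side has $L_1$ norm $\lc(2^k/w)^2\vphi(h)\le2^{k-j}\vphi(h)$.

Next apply Lemma \ref{l:micro} to the dyadic intervals of length $\varrho$, with $w'=0$. For $y$ in a dyadic square of side $2^k\le w$ and center $y_0$,
\[
U''(y)^2\lc2^n4^{-j}\sum_I\int_{y+\Sigma_j(I)}G_I\le2^n4^{-j}\sum_I\int_{y_0+CT_{j,I}}G_I .
\]
The right side is constant on these squares and has $L_1$ norm $\lc2^n\varrho\,\vphi(h)$. It also controls $(\E_kU'')^2$. \qed

\subsection{Proof of Lemma \ref{l:coarse}}
Here and in Section \ref{s:fine} we work in the Hilbert space
\[
\mathcal H=L_2\big(\R^2\times[0,1),\,dy\,d\nu;\,L_2(\M)\big),
\]
with norm $\|\cdot\|$. Bounded $\M$-valued functions of $(y,\theta)$ act on it by left multiplication. Put $a(y,\theta)=f(y)^{1/2}$, so that $\|a\|^2\le\|f\|_1$.

We may assume $J=\{0,\dots,n-1\}$. A \emph{box of scale $j$} is a set $T\times I$, where $I\subset[0,1)$ is dyadic, $|I|\ge\delta$, and $T$ belongs to a fixed tiling of $\R^2$ by translates of $T_{j,I}$. Put $\kappa=1/W$. We call $b\in\mathcal H$ \emph{$j$-light} if
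\[
\int_{T\times I}bb^*\,dy\,d\nu\le\kappa|T|\qquad\text{for every box of scale }j .
\]

\emph{Removing the heavy boxes}. We modify a projection-valued function $q(y,\theta)$, starting from $q=1$. For $j=n-1,\dots,0$ in turn, visit cyclically and infinitely often the finitely many boxes of scale $j$ on which $f\neq0$. At a visit to $T\times I$, put
\[
p=\one_{(\kappa|T|,\infty)}\Big(\int_{T\times I}qfq\Big),
\]
and replace $q$ by $q\wedge(1-p)$ on $T\times I$. Since $q-q\wedge(1-p)\ge qpq$, this lowers $\|qa\|^2$ by at least
\[
\tau\Big(p\int_{T\times I}qfq\Big)\ge\kappa|T|\tau(p).
\]
Let $q_j$ be the strong limit of $q$ at the scale $j$, and put $a_j=q_ja$. The decrements tend to zero, so $a_j$ is $j$-light. Moreover $q_j\le q_{j+1}$, so the differences $a_{j+1}-a_j$ are orthogonal.

Let $1-e(x)$ be the supremum of the projections $p$ over all visits with $x\in3T$. Then $\vphi(1-e)\le9W\|f\|_1$.

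Let $h_j\le e$. For $\theta$ in a dyadic interval $I$ of length $\delta$, put $\bar u_j(y,\theta)=\avg_{y+T_{j,I}}h_j$. This operator annihilates every $p$ removed at $(y,\theta)$ at a scale $\ge j$. Therefore
\[
\vphi(h_jB_jf)=\inn{\bar u_ja}a=\inn{\bar u_ja_j}{a_j}.
\]
Choose an even Schwartz function $\eta\ge0$ with $\eta\ge1$ on $[-2,2]$ and with $\hat\eta$ supported in $[-1,1]$. Put
\[
w_{j,s}(y,\theta)=\iint h_j\big(y+2^jr\ga_\theta+(2^{j-s}z,0)\big)\eta(r)\eta(z)\,dr\,dz .
\]
Then $\bar u_j\lc w_{j,6n}=w_{j,0}+u_j$, where $u_j=\sum_{s=1}^{6n}(w_{j,s}-w_{j,s-1})$. The kernel of $w_{j,0}$ is $O(4^{-j}(1+2^{-j}|y|)^{-3})$, uniformly in $\theta$. So lightness for $I=[0,1)$ gives $\inn{w_{j,0}a_j}{a_j}\lc\kappa\vphi(h_j)$.

\emph{The $L_2$ estimate}. We claim that if $b$ is $j_0$-light and $S\subset J\cap[j_0,\infty)$, then
\begin{equation}\label{e:L2}
\Big\|\sum_{j\in S}u_jb\Big\|^2\lc n\kappa\sum_{j\in S}\vphi(h_j).
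\end{equation}
Put $F_s=\sum_{j\in S}(w_{j,s}-w_{j,s-1})$. On a box $T\times I$ of scale $j_0$ with $|I|=2^{-s}$, use the vector fields
\[
D_1=2^{j_0-s}\partial_1,\qquad D_2=2^{j_0}\ga_{\theta_I}\cdot\nabla,\qquad D_3=2^{-s}\partial_\theta .
\]
By Sobolev's inequality, $|F_s|^2$ is bounded on the box by $C$ times the Lebesgue mean of $\sum_{\iota\in\{0,1\}^3}|D^\iota F_s|^2$. Lightness now gives
\[
\|F_sb\|^2\lc\kappa2^s\sum_\iota\int_0^1\|D^\iota F_s(\cdot,\theta)\|_2^2\,d\theta .
\]
The multiplier taking $h_j$ to $w_{j,s}-w_{j,s-1}$ is
\[
\hat\eta(2^j\xi\cdot\ga_\theta)\big(\hat\eta(2^{j-s}\xi_1)-\hat\eta(2^{j-s+1}\xi_1)\big).
\]
Put $t=2^{j-s}|\xi_1|$. Since $j\ge j_0$, this multiplier is $O(t)$ even after $D^\iota$ is applied. It vanishes unless $t\le1$ and $\theta$ lies in an interval of length $2^{1-s}/t$. Hence its norm in $L_2(d\theta)$ is $\lc2^{-s/2}t^{1/2}\one_{\{t\le1\}}$. The numbers $t^{1/2}\one_{\{t\le1\}}$ have bounded sums both in $j$ and in $s$. The theorem of Plancherel and the inequalities of Minkowski and Cauchy--Schwarz thus give $\sum_s\|F_sb\|^2\lc\kappa\sum_{j\in S}\vphi(h_j)$. Since there are $6n$ values of $s$, \eqref{e:L2} follows.

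\emph{Summation}. Put $j(i)=2^i\lfloor2^{-i}j\rfloor$. We write $\inn{u_ja_j}{a_j}$ as $\inn{u_ja_0}{a_0}$ plus the sum over $0\le i\le\log_2n$ of
\[
\inn{u_ja_{j(i)}}{a_{j(i)}-a_{j(i+1)}}+\inn{a_{j(i)}-a_{j(i+1)}}{u_ja_{j(i+1)}} .
\]
Fix $i$ and group the $j$ according to the value of $j(i)$. The nonzero differences $a_{j(i)}-a_{j(i+1)}$ of distinct groups are orthogonal. Since $j(i+1)\le j(i)\le j$, we can apply \eqref{e:L2} to each group. We obtain
\[
\Big|\sum_j\inn{u_ja_j}{a_j}\Big|\lc\log n\,\Big(n\kappa\sum_j\vphi(h_j)\Big)^{1/2}\|a\|\lc\sum_j\vphi(h_j)+n\kappa(\log n)^2\|f\|_1 .
\]
As $n\kappa(\log n)^2=W$, the proof is complete. \qed

\section{Proof of the lemma related to the fine angular scales}\label{s:fine}

This section proves Lemma \ref{l:fine}. Put $l=\lceil10\log_2n\rceil\le n$.

\subsection{Generations and cells}
Let $\om^*$ be the uncentered Hardy--Littlewood maximal function of $\om$. Put $O_0=\R$ and $O_g=\{\om^*>2^g\}$ for $1\le g\le n$, so that $O_n$ is empty. Let $\I_g$ consist of the maximal dyadic intervals $I\subset[0,1)$ with $|I|\le\delta$ and $100I\subset O_g$. They partition $O_g\cap[0,1)$ and have the following properties.
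\begin{enumerate}
\item[(a)] $\sum_{I\in\I_g}2^g|I|\lc1$, by the maximal theorem.
\item[(b)] The intervals $32I$, $I\in\I_g$, have bounded overlap. Indeed $|I|$ is comparable to $\min(\delta,\operatorname{dist}(\theta,O_g^c))$ for $\theta\in32I$.
\item[(c)] Let $I\in\I_g\setminus\I_{g+1}$. Then $\nu(I)\lc2^g|I|$, and $\nu(I')\lc2^g|I'|$ for every $I'\in\I_{g+1}$ contained in $I$. Indeed, bounded dilates of these intervals meet $O_{g+1}^c$. Also $\om\le2^{g+1}$ a.e.\ outside $O_{g+1}$.
\end{enumerate}

Let $j\ge0$ and $I\in\I_g$, and let $I=I_g\subset\dots\subset I_0$ with $I_k\in\I_k$. A \emph{slab} is a set on which $\lfloor y_2\rfloor$ takes a given value. The \emph{cells of type $(j,g,I)$} are the classes into which the slabs are divided by the values of
\[
\Big\lfloor\frac{y_1-\theta_{I_k}y_2}{2^j|I_k|}\Big\rfloor,\qquad0\le k\le g .
\]
Each such cell $Y$ has ancestors $Y=Y_g\subset\dots\subset Y_0$, where $Y_k$ is of type $(j,k,I_k)$.
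\begin{enumerate}
\item[(d)] If $j'\ge j$, the intersection of a slab with a translate of $CT_{j',I}$ meets $O(n^22^{j'-j})$ cells of type $(j,g,I)$.
\end{enumerate}
To see this, cover the intersection by $O(2^{j'-j})$ parallelograms on which $\lfloor y_2\rfloor$ and the integer part with $k=g$ are constant. On each of them $y_1-\theta_{I_k}y_2$ varies by at most $2^{j+1}|I_k|$. So each is cut by $O(n)$ lines, into $O(n^2)$ pieces.

\subsection{Damping the heavy cells}
For a cell $Y$ of type $(j,g,I)$ put
\begin{gather*}
f(Y)=\int_Yf,\qquad m_Y=2^g4^{-j}f(Y),\qquad D_Y=\sum_{k\le g}m_{Y_k},\\
R_Y=(1+D_Y)^{-1},\qquad\sigma_Y=2^gR_Yf(Y)R_Y .
\end{gather*}
Given $(y,\theta)$, take the largest $g$ with $\theta\in O_g$, the interval $I\in\I_g$ containing $\theta$, and the cell $Y$ of type $(j,g,I)$ containing $y$. Define
\[
D_j(y,\theta)=D_Y,\qquad b_j=(1+D_j)^{-1}a\in\mathcal H .
\]

Let $P=R_{Y_{g-1}}$, with $P=1$ if $g=0$, and let $z=P^{1/2}m_YP^{1/2}$. Then
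\[
R_Ym_YR_Y=P^{1/2}z(1+z)^{-2}P^{1/2}\le Pm_YP .
\]
Since $m_Y$ is a multiple of $f(Y)$, downward induction on $g$ gives
\begin{equation}\label{e:super}
\int_Yb_jb_j^*(y,\theta)\,dy\le R_Yf(Y)R_Y\le Pf(Y)P\qquad(\theta\in I).
\end{equation}
Next, $R_Ym_YR_Y\le D_Y(1+D_Y)^{-2}$, which is at most $1$ and at most $D_Y$. This gives the first two of the bounds
\begin{equation}\label{e:sigma}
\sigma_Y\le4^j,\qquad\sigma_Y\le2^nf(Y_0),\qquad\sum_{Y\subset Y_0}\sigma_Y\le2^gf(Y_0).
\end{equation}
The third, in which $Y$ runs over the cells of one type, follows by iterating the last inequality of \eqref{e:super}.

For $n\le j<2n$ write
\[
u=X_jh_j,\qquad b=b_{j-l},\qquad b'=b_{j+l},\qquad D'=D_{j+l}.
\]
Then $0\le u\le1$ and $a=D'b'+(b'-b)+b$. Hence
\begin{equation}\label{e:three}
\vphi(h_jA_jf)=\|u^{1/2}a\|^2\le3\|u^{1/2}D'b'\|^2+3\|b'-b\|^2+3\inn{ub}b .
\end{equation}

\subsection{The first two terms}
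For a cell $Y$ of type $(j+l,g,I)$, the set
\[
\tilde Y=\{y+2^jr\ga_\theta:\ y\in Y,\ \theta\in I,\ 1/2\le r\le4\}
\]
has measure $\lc2^{2j+l}|I|$. Let $\Gamma=\sum m_Y\one_{\tilde Y}$, the sum being over all these cells and all $n\le j<2n$. By (a), $\|\Gamma\|_1\lc n^22^{-l}\|f\|_1$. We take $e=\one_{[0,1/n]}(\Gamma)$, so that $\vphi(1-e)\lc\|f\|_1$.

Let $h_j\le e$. For $x=y+2^jr\ga_\theta$ with $1/2\le r\le4$ we have $D'(y,\theta)\le\Gamma(x)$, and so $D'^{1/2}h_j(x)D'^{1/2}\le1/n$. Averaging in $r$ gives $D'^{1/2}uD'^{1/2}\le1/n$. Thus
\[
\|u^{1/2}D'b'\|^2\le n^{-1}\inn{D'b'}{b'}\le n^{-1}\|f\|_1 ,
\]
and the first terms in \eqref{e:three} add up to $O(\|f\|_1)$.

For the second term, let $Y$ be of type $(j+l,g,I)$ and $\theta\in I$. By (d), \eqref{e:super} and \eqref{e:sigma},
\[
\int_Ybb^*\,dy\lc n^22^{2l}\cdot2^{-g}4^{j-l}.
\]
Pairing this with $m_Y$ and summing, we get $\inn{D'b}b\lc n^34^{-l}\|f\|_1$. Since $(1+D')b'=a$ and $\|b\|^2\le\inn ab$,
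\[
\|b'-b\|^2\le\inn{(1+D')(b'-b)}{b'-b}\le\inn a{b_{j+l}}-\inn a{b_{j-l}}+\inn{D'b}b .
\]
The numbers $\inn a{b_k}$ lie in $[0,\|f\|_1]$. So the sum over $j$ telescopes, and the second terms in \eqref{e:three} add up to $O(l\|f\|_1)$.

\subsection{The third term}
Fix $j$ and write $h=h_j$. All cells below have first index $j-l$. Put $u_g=X_jS_{2^j|I|}h$ for $\theta\in I\in\I_g$, and $u_g=u$ for $\theta\notin O_g$. Then
\[
u=u_0+\sum_{g<n}v_g,\qquad v_g=u_{g+1}-u_g .
\]
Here $\|v_g\|_\infty\le1$, and $v_g$ vanishes unless $\theta$ lies in some $I\in\I_g\setminus\I_{g+1}$.

For a cell $Y$ belonging to an interval $I$, put
\[
\Sigma_Y=\bigcap_{\tilde y\in Y}\big(\tilde y+\Sigma_j(32I)\big).
\]
We have
\begin{equation}\label{e:geom}
y+2^jr\ga_\theta+(2^j|I|z,0)\in\Sigma_Y\qquad(y\in Y,\ \theta\in I,\ \tfrac12\le r\le4,\ |z|\le1).
\end{equation}
Indeed, the difference $x$ between this point and any $\tilde y\in Y$ satisfies $2^{j-2}\le x_2\le2^{j+3}$ and $|x_1-\theta_Ix_2|\le2^{j+2}|I|$.

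For $g=0$, \eqref{e:geom} gives $u_0\lc(4^j\delta)^{-1}\int_{\Sigma_Y}h$ on $Y\times I$. Also $\int_Ybb^*dy\le f(Y)$ by \eqref{e:super}, and $\Sigma_j(32I)\subset T_{j+7,I}$. Therefore
\[
\inn{u_0b}b\lc\vphi(hB_{j+7}f).
\]
It remains to prove that, for each $g$,
\begin{equation}\label{e:vg}
\|v_gb\|^2\lc n^{-4}\big(\vphi(h)+\|f\|_1\big).
\end{equation}
This implies $|\inn{v_gb}b|\lc n^{-2}(\vphi(h)+\|f\|_1)$, which can be summed over $g$ and $j$ to finish the proof of Lemma \ref{l:fine}.

For $I\in\I_g$, tile the plane by translates $T$ of $T_{j,I}$, and assign each cell $Y$ of type $(j-l,g,I)$ to one tile that it meets. Let $\sigma_T$ be the sum of the $\sigma_Y$ assigned to $T$, and put
\[
c_T=\one_{[0,\,n^{-4}4^j]}(\sigma_T).
\]
Define $c(y,\theta)=c_T$ on $Y\times I$ when $Y$ is assigned to $T$. We estimate $v_gcb$ and $v_g(1-c)b$ separately.

\emph{Estimate of $v_gcb$}. Let $G_I$ be given by Lemma \ref{l:micro} for the family $\I_g$. Fix $I\in\I_g\setminus\I_{g+1}$ and a cell $Y$ assigned to $T$. Put $\tilde f(y)=c_TR_Yf(y)R_Yc_T$.

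Let $I'\in\I_{g+1}$ lie in $I$, and let $Y'\subset Y$ be of type $(j-l,g+1,I')$. By \eqref{e:micro} and \eqref{e:geom}, on $Y'\times I'$ we have $v_g^2\lc(4^j|I'|)^{-1}\int_{\Sigma_{Y'}}G_I$. This bound does not depend on $(y,\theta)$. So \eqref{e:super} and (c) give
\[
\int_{Y'\times I'}\tau(|v_gcb|^2)\,dy\,d\nu\lc2^g4^{-j}\int_{Y'}\tau\Big(\tilde f(y)\int_{y+\Sigma_j(32I')}G_I\Big)dy .
\]
For $\theta\in I\setminus O_{g+1}$ we have $b=R_Ya$ on $Y$, and $\om\le2^{g+1}$. By \eqref{e:micro} with $w'=0$, the integral over $Y\times(I\setminus O_{g+1})$ satisfies the same bound with $Y$ and $\Sigma_j(I)$ in place of $Y'$ and $\Sigma_j(32I')$.

For $y\in Y$, all these sectors lie in $CT$, and they have bounded overlap by (b). Adding up, we obtain
\[
\|v_gcb\|^2\lc4^{-j}\sum_{I,T}\tau\Big(c_T\sigma_Tc_T\int_{CT}G_I\Big)\lc n^{-4}\sum_I\|G_I\|_1\lc n^{-4}\vphi(h).
\]

\emph{Estimate of $v_g(1-c)b$}. By \eqref{e:super} and (c),
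\begin{equation}\label{e:heavy}
\|v_g(1-c)b\|^2\lc\sum_{I,T}|I|\,\tau((1-c_T)\sigma_T)\le n^44^{-j}\sum_{I,T}|I|\sum_{Y,Y'}\tau(\sigma_Y\sigma_{Y'}),
\end{equation}
where $Y$ and $Y'$ run over the cells assigned to $T$.

Consider first the pairs lying in equal or adjacent slabs. For a given $Y$ there are $O(n^22^l)$ such $Y'$, and $\sigma_{Y'}\le4^{j-l}$. By (a) and \eqref{e:sigma}, $\sum_I|I|\sum_Y\tau(\sigma_Y)\lc\|f\|_1$. So these pairs contribute $O(n^62^{-l}\|f\|_1)=O(n^{-4}\|f\|_1)$ to \eqref{e:heavy}.

For the other pairs, all $y\in Y_0$ and $y'\in Y_0'$ satisfy
\begin{equation}\label{e:far}
|y_2-y_2'|\ge1,\qquad y-y'\in CT_{j,I_0}.
\end{equation}
For given $Y$ and $Y_0'$ there are $O(n^22^l)$ choices of $Y'$. We use the second bound of \eqref{e:sigma} for $\sigma_{Y'}$, the third for $\sigma_Y$, and $\sum_{I\subset I_0}|I|\le\delta$. For given $y,y'$, condition \eqref{e:far} holds for $O(2^j)$ intervals $I_0$. So these pairs contribute at most a constant times
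\[
n^44^{-j}\cdot n^22^l\,4^n\delta\,2^j\iint_{|y-y'|\le C2^j}\tau(f(y)f(y'))\,dy\,dy' .
\]
Since $\E_{2n-1}f\le4$, the double integral is $O(4^{2n}\|f\|_1)$. As $\delta=2^{-6n}$ and $j\ge n$, the contribution is $O(n^{16}2^{-n}\|f\|_1)$. This proves \eqref{e:vg} and Lemma \ref{l:fine}. The proof of Theorem \ref{t:plane} is complete. \qed

\section{Proof of Theorem \ref{t:counter}}\label{s:counter}

All functions in this section are scalar, and the notation is independent of the previous sections. Put $m=d-1$ and write the points of $\R^d$ as $(x,t)\in\R^m\times\R$. To a bounded probability density $\om$ on $[0,1]^m$ we associate the kernel $\Om(x,t)=\om(x/t)\one_{\{t>0\}}$, whose norm in $L_1(\Sp^{d-1})$ is comparable to $1$. Let $W(\om)$ be the weak type $(1,1)$ norm of $M_\Om$. Splitting $(0,\rho)$ dyadically and changing variables, we get
\begin{equation}\label{e:lines}
\frac1\rho\int_0^\rho\!\!\int f(x-r\theta,t-r)\om(\theta)\,d\theta\,dr\lc M_\Om f(x,t)\qquad(f\ge0,\ \rho>0).
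\end{equation}

\begin{proposition}\label{p:lower}
Let $L$ be a large integer.
\begin{enumerate}
\item[(i)] If $m\ge3$, there is $\om$ with $\log\|\om\|_\infty\lc L^7$ and $W(\om)\gc\log L$.
\item[(ii)] If $m\ge5$, there is $\om$ with $\log\|\om\|_\infty\lc L^m\log L$ and $W(\om)\gc L^{m/2-2}$.
\end{enumerate}
\end{proposition}

This implies Theorem \ref{t:counter}. Indeed, in either case we can choose such kernels $\Om_k$ with $W(\om_k)\ge4^k\psi(\|\Om_k\|_\infty)$. Put $c_k=2^{-k}/\psi(\|\Om_k\|_\infty)$ and $\Om=\sup_kc_k\Om_k$. The supremum is attained almost everywhere, so $\Om\psi(\Om)\le\sum_k2^{-k}\Om_k$ is integrable. On the other hand, the weak type norm of $M_\Om$ is at least $c_kW(\om_k)\ge2^k$ for every $k$.

\subsection{A random cascade}
Fix $m_0\le m$ and put
\[
\mathbf A=\{0,\dots,L-1\}^{m_0}\times\{0\}^{m-m_0},\qquad D=\#\mathbf A=L^{m_0}.
\]
For $\zeta\in\R^m$, let $g(\zeta)=D$ if the first $m_0$ coordinates of $\zeta$ lie in $\Z+[0,1/L)$, and $g(\zeta)=0$ otherwise. For $\zeta$ uniform in $[0,1)^m$ and any $v,v'\in\R^m$,
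\begin{equation}\label{e:g}
\EE g(\zeta+v)=1,\qquad\EE|g(\zeta+v)-g(\zeta+v')|\lc L|v-v'| .
\end{equation}

The cascade depends on a depth $K$, numbers $\eps_1,\dots,\eps_K\in[0,1/2]$, positive integers $H_1,\dots,H_K$, and a random variable $s\in[1,2]$ independent of $\zeta$. For every word $\bb$ of length less than $K$ in the alphabet $\mathbf A$, and every $l\in\Z$, take an independent copy $(\zeta_{\bb,l},s_{\bb,l})$ of $(\zeta,s)$. For $t\in\R$ and $i\in\Z$ define
\begin{equation}\label{e:Y}
Y(t,i)=D^{-K}\sum_{\ba\in\mathbf A^K}\prod_{k=1}^Kg\big(\zeta_{\bb,l}+s_{\bb,l}(t-i)(1-\eps_k)a_k\big),
\end{equation}
where in the $k$th factor $\bb=(a_1,\dots,a_{k-1})$ and $l=\lfloor i/H_k\rfloor$. Given $R\ge1$, put
\[
Y^*(t)=\sup_{1/L\le\rho\le R}\ \frac1\rho\sum_{i\ge0,\ 0<t-i\le\rho}Y(t,i).
\]

\begin{lemma}\label{l:real}
Let $N\ge(D^KR)^{20}$ be an integer with $N\eps_k\in\Z$ for all $k$. There is $\om$ with $\log\|\om\|_\infty\lc K\log N$ such that, for all $\lambda\ge1$ and all positive integers $J$,
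\[
W(\om)\gc\lambda\Big(\frac1J\int_0^J\PP\{Y^*(t)\ge\lambda\}\,dt-N^{-1/4}\Big).
\]
\end{lemma}

\begin{proof}
Put $P_k=N^{-3k}$ and $\eta=P_{K+1}$. For a word $\bb$ let $\theta_\bb=\sum_kP_k(1-\eps_k)b_k$. Let $\om$ be the mean, over $\ba\in\mathbf A^K$, of the uniform densities on the cubes $\theta_\ba+[0,\eta]^m$. Then $\|\om\|_\infty\le\eta^{-m}$.

Define a random function $G$ on the torus $\R^m/N^2\Z^m$ as follows. Cut the torus into cubes of side $N$ by a uniformly translated grid. On the cube with corner $y_0$ put $G(y)=g(\zeta-s(y-y_0))$, using an independent copy of $(\zeta,s)$ for each cube. Take independent copies $G_{k,l}$ of $G$, and put
\[
F_i(x)=\prod_{k=1}^KG_{k,\lfloor i/H_k\rfloor}(x/P_k),\qquad f_i(x,t)=\eta^{-1}F_i(x)\one_{[i,i+\eta]}(t).
\]
Note that $\EE F_i(x)=1$. For $\eta\le t-i\le R$, let
\[
Z(x,t,i)=\int_0^\infty\!\!\int f_i(x-r\theta,t-r)\om(\theta)\,d\theta\,dr .
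\]
This is a mean of $F_i(x-r\theta)$ over $\ba\in\mathbf A^K$, $\theta\in\theta_\ba+[0,\eta]^m$ and $r\in[t-i-\eta,t-i]$.

Fix $(x,t)$. For a word $\bb$ of length $k-1$ we have $\theta_\bb/P_k\in N^2\Z^m$. Put $y_\bb=(x-t\theta_\bb)/P_k$. If $\ba$ begins with $\bb$, then for $r$ and $\theta$ as above,
\begin{equation}\label{e:arg}
(x-r\theta)/P_k\equiv y_\bb-(t-i)(1-\eps_k)a_k+O(RLN^{-3})\pmod{N^2\Z^m}.
\end{equation}
For distinct words $\bb,\bb'$ of length $k-1$, the vector $z=(\theta_\bb-\theta_{\bb'})/(P_kN^2)$ is a nonzero integer vector. The points $y_\bb$ and $y_{\bb'}$ can lie in one cube only if every coordinate of $tz$ is within $1/N$ of an integer. Call $t$ \emph{good} if this happens for no pair of words and the fractional part of $t$ is at least $\eta$. In each unit interval the remaining $t$ have measure at most $2KD^{2K}/N+\eta\le N^{-1/2}$.

Let $t$ be good. On the cube containing $y_\bb$ we can write
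\[
G_{k,l}(y_\bb-v)=g(\zeta_{\bb,l}+s_{\bb,l}v).
\]
Given the grids, the pairs $(\zeta_{\bb,l},s_{\bb,l})$ are independent copies of $(\zeta,s)$, with $\zeta_{\bb,l}$ read modulo $\Z^m$. We use them to define $Y$. The point \eqref{e:arg} lies outside this cube with probability $O(RL/N)$. By \eqref{e:g}, the $k$th factors in $F_i(x-r\theta)$ and in \eqref{e:Y} therefore differ by $O(DRL/N)$ in $L_1(\PP)$. These pairs of factors are independent for different $k$, and all factors are nonnegative with mean $1$. Hence
\[
\EE|Z(x,t,i)-Y(t,i)|\lc KDRL/N .
\]
Define $Z^*$ from $Z$ as $Y^*$ was defined from $Y$. By Markov's inequality,
\[
\PP\{Z^*(x,t)\ge\lambda/2\}\ge\PP\{Y^*(t)\ge\lambda\}-N^{-1/2}.
\]

Finally, let $f$ be the restriction of $\sum_{0\le i<J}f_i$ to $\{|x|_\infty\le T+R\}$. Then $\EE\|f\|_1=J(2T+2R)^m$. By \eqref{e:lines}, $Z^*\lc M_\Om f$ when $|x|_\infty\le T$ and $t\in(0,J)$ is good. Apply the weak type inequality to $f$, take expectations, and let $T\to\infty$.
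\end{proof}

\subsection{Proof of Proposition \ref{p:lower}(i)}
Take $m_0=3$, $K=L^3$, $\eps_k=0$, $H_k=R=J=1$ and $N=D^{20K}$, and let $s$ be uniform in $[1,2]$. Then $K\log N\lc L^7$. Let $C_0/L\le t\le1/C_0$ with $C_0$ a large constant, and put $\Lambda=Lt$.

The variable $Y=Y(t,0)$ counts the nonzero products in \eqref{e:Y}. So it is the size of the $K$th generation of a Galton--Watson process with offspring
\[
\xi=\#\{a\in\mathbf A:\ g(\zeta+sta)\ne0\},\qquad\EE\xi=1 .
\]
We claim that
\begin{equation}\label{e:xi}
\EE\xi^2\lc\Lambda,\qquad\PP\{\xi\ge c\Lambda^3\}\gc\Lambda^{-5}.
\end{equation}

Put $\beta=st$, which is uniform in $[t,2t]$. Averaging over $\zeta$ gives $\EE\xi^2\le\EE\,n(\beta)^3$, where $n(\beta)$ is the number of points of the lattice
\[
\{(b/L,\ L(\beta b-z)):\ b,z\in\Z\}
\]
in $(-1,1)^2$. This lattice is unimodular, so $n(\beta)\lc1+1/\mu$, where $\mu$ is the length of its shortest nonzero vector. Thus, if $n(\beta)>v$ and $v$ exceeds a large constant, there are integers $b,z$ with
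\[
0<b\le CL/v,\qquad|\beta b-z|\le C/(Lv).
\]
Since $\beta\ge1/L$, we must have $z\ge1$. Hence $b\ge1/(4t)$, and so $v\lc\Lambda$. For each such $b$, the number $\beta b$ is uniform in an interval of length at least $1/4$, so the second condition has probability $O(1/(Lv))$. Therefore $\PP\{n(\beta)>v\}$ is $O(v^{-2})$, and it vanishes for $v\ge C\Lambda$. This gives the first bound in \eqref{e:xi}.

For the second bound, consider the integers $b\in[2/(3t),1/t]$. The intervals $[1/b,\,1/b+1/(2L^2)]$ are disjoint and lie in $[t,2t]$. So $\beta$ belongs to one of them with probability $\gc\Lambda^{-2}$. Given this, the first three coordinates of $\zeta$ lie in $b^{-1}\Z+[0,1/(2L))$ with probability $(b/2L)^3\gc\Lambda^{-3}$. In that case a whole residue class of $a$ modulo $b$ is counted, and $\xi\ge\lfloor L/b\rfloor^3$. This proves \eqref{e:xi}.

We now follow the classical proof of Kolmogorov's estimate for critical processes. Let $\sigma_k$ be the probability that the $k$th generation is nonempty. Then
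\[
\sigma_k-\sigma_{k+1}=\EE\big[\xi\sigma_k-1+(1-\sigma_k)^\xi\big].
\]
The bracket is nonnegative, and it is $\gc\min(\xi\sigma_k,\xi^2\sigma_k^2)$ when $\xi\ge2$. By \eqref{e:xi},
\[
\sigma_k-\sigma_{k+1}\gc\Lambda^{-2}\sigma_k\min(1,\Lambda^3\sigma_k).
\]
Hence $\sigma_k\le\Lambda^{-3}$ after $O(\Lambda^2\log\Lambda)\le K/2$ steps. From then on $1/\sigma_{k+1}-1/\sigma_k\gc\Lambda$. So $\sigma_K\le C_1/(K\Lambda)$ for some constant $C_1$.

It follows that $\EE[Y;\,Y\ge K\Lambda/(2C_1)]\ge1/2$. On the other hand, $\EE Y^2=1+K\operatorname{Var}\xi\lc K\Lambda$. By the Cauchy--Schwarz inequality and $Y^*(t)\ge Y/t$,
\[
\PP\Big\{Y^*(t)\ge\frac{KL}{2C_1}\Big\}\gc\frac1{KLt}.
\]
Lemma \ref{l:real} now gives $W(\om)\gc\int_{C_0/L}^{1/C_0}dt/t\gc\log L$. \qed

\subsection{Proof of Proposition \ref{p:lower}(ii)}
Take $m_0=m$, $s=1$, $K=\lfloor L^{m/2}\rfloor$ and $Q=L^{10m}$. Put
\[
R_k=Q^{2(K-k)+1},\qquad H_k=QR_k,\qquad\eps_k=\frac1{LR_k},
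\]
and let $R=R_1$, $J=H_1$ and $N=(D^KR)^{20}$. Then $K\log N\lc L^m\log L$.

We consider $t=i_0+u$, where $1/(2L)\le u\le1/L$ and $i_0\in[0,J)$ is an integer whose residue modulo $H_k$ is at least $R_k$ for every $k$. These $t$ fill a proportion at least $1/(4L)$ of $[0,J]$. Put $\pi=(2L)^{-m}$. We will show that for each of them
\begin{equation}\label{e:goal}
\PP\{Y^*(t)\ge cL^{m-1}\}\gc K\pi .
\end{equation}
Lemma \ref{l:real} then gives $W(\om)\gc L^{m-2}K\pi\gc L^{m/2-2}$.

For a word $\bb$ of length $k-1$ write $\zeta_\bb=\zeta_{\bb,\lfloor i_0/H_k\rfloor}$. Let $r$ be an integer with $0\le r\le R_k$. By the choice of $i_0$ and the periodicity of $g$, the factor of index $k'\le k$ in $Y(t,i_0-r)$ equals
\[
g\big(\zeta_\bb+(u-(r+u)\eps_{k'})a_{k'}\big),\qquad\bb=(a_1,\dots,a_{k'-1}).
\]
Let $\tilde Y_k(r)$ be obtained from $Y(t,i_0-r)$ by replacing these factors, for $k'<k$, by $g(\zeta_\bb+ua_{k'})$. Since $R_k\eps_{k'}\le1/(LQ^2)$, \eqref{e:g} gives
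\begin{equation}\label{e:frozen}
\EE|Y(t,i_0-r)-\tilde Y_k(r)|\lc KL/Q^2 .
\end{equation}

\emph{Marked words}. Declare the empty word \emph{alive}. Declare $\bb a$ alive if $\bb$ is alive and $g(\zeta_\bb+ua)\ne0$. This defines a Galton--Watson tree with mean offspring $1$. The numbers $0,u,\dots,(L-1)u$ are $1/(2L)$-separated modulo $1$, so each word has at most $2^m$ alive children.

Call a word $\bb$ of length less than $K$ \emph{marked} if it is alive and $\zeta_\bb\in[0,1/(2L))^m$. The number $\mathcal N$ of marked words has mean $K\pi$. The number of alive words has second moment $O(K^3)$. So the pairs in which neither word extends the other contribute $O(K^3\pi^2)$ to $\EE\mathcal N^2$. Each alive child of a marked word has on average at most $K\pi$ marked descendants, itself included. So the other pairs contribute $O(K\pi+K^2\pi^2)$. Since $K^2\pi\le1$, we get $\EE\mathcal N^2\lc K\pi$. Therefore
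\begin{equation}\label{e:marked}
\PP\{\mathcal N>0\}\gc K\pi .
\end{equation}

\emph{The deeper levels}. For a word $\bc$ of length $k\ge1$, let $Y_\bc(r)$ be the mean, over all $\ba$ extending $\bc$, of the product of the factors of index greater than $k$ in $Y(t,i_0-r)$. It has expectation $1$, and $Y_\bc=1$ if $k=K$. We claim that for every interval $S$ of at least $R_k/(4L)$ integers,
\begin{equation}\label{e:deep}
\EE\Big|\avg_{r\in S}Y_\bc(r)-1\Big|^2\le CD^2L/Q\le1 .
\end{equation}
We use downward induction on $k$. Split $S$ according to the value of $\lfloor(i_0-r)/H_{k+1}\rfloor$. The sums of $Y_\bc$ over the pieces are independent. Since $Y_\bc\le\sum_{a\in\mathbf A}Y_{\bc a}$, the induction hypothesis, applied to full blocks of length $H_{k+1}$, bounds the $L_2$ norm of each sum by $2DH_{k+1}$. So the variance in \eqref{e:deep} is $O(D^2H_{k+1}/\#S)$. As $R_k=QH_{k+1}$, the claim follows.

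\emph{Conclusion}. Let $S_k$ be the set of integers $r$ with
\[
0\le u-(r+u)\eps_k\le\frac1{2L^2}.
\]
It is an interval of at least $R_k/(4L)$ positive integers, and $r+u\le R_k$ on it. Suppose that a word $\bb$ of length $k-1$ is marked. For $r\in S_k$ and every $\ba$ extending $\bb$, the first $k$ factors in $\tilde Y_k(r)$ all equal $D$. Hence
\[
\tilde Y_k(r)\ge\sum_{a\in\mathbf A}Y_{\bb a}(r)\qquad(r\in S_k).
\]
The right side is independent of the event that $\bb$ is marked. By \eqref{e:deep}, its mean over $S_k$ is less than $D/2$ with probability $O(D^2L/Q)$. So the probability that this happens for some marked word is $O(K\pi D^2L/Q)$. By \eqref{e:frozen}, the probability that
\[
\avg_{r\in S_k}|Y(t,i_0-r)-\tilde Y_k(r)|\ge1\quad\text{for some }k
\]
is $O(K^2L/Q^2)$. Both probabilities are $o(K\pi)$ as $L\to\infty$. In view of \eqref{e:marked}, with probability $\gc K\pi$ there is a $k$ such that
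\[
Y^*(t)\ge\frac{\#S_k}{R_k}\Big(\frac D2-1\Big)\gc L^{m-1}.
\]
This is \eqref{e:goal}. The proofs of Proposition \ref{p:lower} and Theorem \ref{t:counter} are complete. \qed

\end{document}
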